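\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bbox}{\nolinebreak\hfill$\blacksquare$\medbreak\par}
\newcommand{\R}{\mathbb{R}}
\newcommand{\avg}{\mathop{\rm avg}}
\newcommand{\osc}{\mathop{\rm osc}}
\newtheorem{theo}{Theorem}
\newtheorem{lemm}{Lemma}

\title{The optimal smallness condition for elliptic systems in diagonal form}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

{\em Abstract --- We study weak solutions, bounded by $M$, of diagonal elliptic systems with measurable
coefficients whose right hand side has quadratic growth, with constant $a$, and obeys a one-sided condition,
with constant $a^*\in[0,1)$. Such solutions are known to be continuous if $aM+a^*<2$, and in dimension at least
three the one-sided condition alone is known to be insufficient. We determine the exact range: H\"older
continuity and the Liouville theorem hold for all such systems if and only if $aM\leq R(a^*)$, where
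$R(a^*)>2-a^*$ is computed from an ordinary differential equation.}

\section*{Introduction}
Let $m\geq 3$ and $n\geq 2$, let $\Omega\subset\R^m$ be open and let $A$ be a measurable field of symmetric
matrices on $\Omega$ such that $|\xi|^2\leq A\xi\cdot\xi\leq\Lambda|\xi|^2$. For
$u\in W^{1,2}_{loc}(\Omega,\R^n)$ we set
\[
Lu:={\rm div}(A\nabla u),\qquad Q:=\sum_{i=1}^nA\nabla u^i\cdot\nabla u^i .
\]
Given constants $a,M>0$ and $a^*,b\geq0$, we call $u$ a {\em solution} if $-Lu=f$ in the sense of
distributions, where $f$ is a function such that, almost everywhere,
\begin{equation}\label{system}
|f|\leq aQ+b,\qquad \langle u,f\rangle\leq a^*Q+b,\qquad |u|\leq M .
\end{equation}
Harmonic maps written in a chart are the standard example. Multiplying $u$ by a constant leaves $aM$ and $a^*$
unchanged, and the question is to know for which pairs $(aM,a^*)$ all solutions are continuous.

The answer can be read off from the same inequalities in one variable. For $0\leq c<1$ let $R(c)$ be the infimum
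of $\max|\gamma|$ over all nonconstant ${\cal C}^2$ maps $\gamma:[0,1]\longrightarrow\R^2$ such that
\begin{equation}\label{loop}
\gamma(0)=\gamma(1),\qquad |\gamma''|\leq|\gamma'|^2,\qquad -\langle\gamma,\gamma''\rangle\leq c|\gamma'|^2 .
\end{equation}

\begin{theo}\label{Main}
Let $0\leq a^*<1$.
\begin{itemize}
\item[(i)] Assume that $aM\leq R(a^*)$. There exist $C,\mu>0$, depending only on $m,n,\Lambda,a,a^*,M$, such
that any solution on a ball $B(x,r)$ with $br^2\leq1$ satisfies
\begin{equation}\label{holder}
\osc_{B(x,\rho)}u\leq C(\rho/r)^\mu,\qquad 0<\rho\leq r .
\end{equation}
In particular, if $b=0$, any solution on $\R^m$ is constant.
\item[(ii)] Assume that $aM>R(a^*)$. Then, with $b=0$ and for some $\Lambda$, there exist a nonconstant
continuous solution on $\R^m$, and a solution on $\R^m$ which is discontinuous at one point. In both examples $A$
is scalar and takes only the values $1$ and $\Lambda$, and (\ref{system}) holds with $|\nabla u|^2$ in place of $Q$.
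\end{itemize}
\end{theo}
The function $R$ is obtained as follows. For $\theta_0\in[0,\pi/2)$ solve
\[
r\,h'(r)=ch+\sqrt{(r^2-c^2)(r^2-h^2)},\qquad h\Big(\sqrt{c^2+(1-c)^2\tan^2\theta_0}\Big)=c .
\]
Then $R(c)$ is the minimum with respect to $\theta_0$ of the unique root $r$ of
\[
\arccos\frac{h(r)}{r}+\sqrt{r^2-c^2}-c\arccos\frac cr=(1-c)(\pi+\tan\theta_0-\theta_0).
\]
We shall see that $R$ is continuous, that $R(c)>2-c$ for all $c$, that $R(0)<\pi$ and that $R(c)\to1$ as
$c\to1$. A numerical integration, which plays no role in the proofs, gives $R(0)\approx2.7$.\\

\noindent
Wiegner \cite{Wiegner1} and Hildebrandt and Widman \cite{HW} proved H\"older continuity under the condition
$aM+a^*<2$. The map $x/|x|$ on $\R^3$ has $aM=a^*=1$, so this condition is sharp at the point $(1,1)$, and for
$n\geq3$ nothing remains to be decided when $a^*\geq1$. Hildebrandt and Widman conjectured that $a^*<1$ is
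sufficient by itself. This is true in two variables \cite{Wiegner2}, but it was disproved for $m\geq3$ by Struwe
\cite{Struwe}; see also the counterexamples of Meier \cite{Meier} and Ivert \cite{Ivert}, and the accounts in
\cite{Hildebrandt} and \cite{Giaquinta}. Other structure conditions are treated in \cite{BBF}. As far as I know,
the position of the frontier between regularity and irregularity had remained unknown for every $a^*\in[0,1)$.
Theorem \ref{Main} locates it, shows that it lies strictly beyond the line $aM+a^*=2$, and shows that regularity
still holds on it.\\

\noindent
{\em Comments on the proof:} as in Caffarelli's argument \cite{Caffarelli}, we shrink the range of a solution by
applying the weak Harnack inequality to convex functions of it (see Kendall \cite{Kendall} for the role of
convexity in the case of harmonic maps). The condition $aM+a^*<2$ comes from enclosing the range in balls. We
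replace the balls by bodies of revolution whose meridians have exactly the least curvature that (\ref{system})
permits. They are built in Section 2, and Theorem \ref{MaxPrinciple} allows us to slide them over the set of limit
values of a blow-up sequence. This gives (i) when $aM<R(a^*)$. On the critical curve the barriers are no longer
strict, and Section 5 excludes contact by a strong maximum principle and a rigidity argument. The meridians are
themselves solutions of (\ref{loop}). In Section 6 we spread one of them across a spherical shell and join the
two sides of the shell by a thin, highly conducting wire. This changes the solution very little, because a segment
has zero capacity when $m\geq3$, and it yields (ii).

\section{Preliminaries}
\subsection{Notations and linear theory}
We write $c:=a^*$ and, until the end of Section 5, we normalise $a=1$. We set $B_r:=B(0,r)\subset\R^m$. Suprema,
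ranges and oscillations are essential ones, the oscillation is the diameter of the range, and $\avg$ denotes a
mean value. For a solution $u$ and $\Phi\in{\cal C}^2(\R^n)$ we have
\begin{equation}\label{chain}
L(\Phi\circ u)=\sum_{i,j}\partial_{ij}\Phi(u)\,A\nabla u^i\cdot\nabla u^j-\langle\nabla\Phi(u),f\rangle ,
\end{equation}
where the matrix $(A\nabla u^i\cdot\nabla u^j)$ is nonnegative and has trace $Q$. In particular
\begin{equation}\label{square}
L|u|^2\geq2(1-c)Q-2b .
\end{equation}
We use three classical facts.
\begin{itemize}
\item {\em The weak Harnack inequality} (\cite{GT}, Theorem 8.18). There exist $\delta\in(0,1)$ and $C$,
depending on $m$ and $\Lambda$, such that if $v\in W^{1,2}(B_{4r})$ satisfies $v\leq K$ and $Lv\geq-\beta$, with
constants $K$ and $\beta\geq0$, then
\begin{equation}\label{harnack}
\sup_{B_r}v\leq(1-\delta)K+\delta\avg_{B_{2r}}v+C\beta r^2 .
\end{equation}
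\item {\em The Green function} of $L$ on $\R^m$ is at most $C(m,\Lambda)|x-x'|^{2-m}$, see \cite{LSW}.
\item {\em $H$-compactness} (see \cite{MT}). Any sequence $A_i$ as above has a subsequence for which there
exists a symmetric $A$, with the same bounds and the following property. If $v_i\rightharpoonup v$ in
$W^{1,2}_{loc}$ and ${\rm div}(A_i\nabla v_i)$ is precompact in $W^{-1,2}_{loc}$, then
$A_i\nabla v_i\to A\nabla v$ and $A_i\nabla v_i\cdot\nabla v_i\to A\nabla v\cdot\nabla v$ as distributions.
\end{itemize}

\subsection{Sharp points}
For $y\in\R^n$ and a unit vector $\nu$ we let
\[
k(y,\nu)=k_c(y,\nu):=\inf_{\lambda\geq0}\big(\lambda c+|\nu-\lambda y|\big)\leq1 .
\]
Writing $\nu=\lambda u+(\nu-\lambda u)$ we see that $\langle\nu,f\rangle\leq k(u,\nu)Q$ when $b=0$. A point $y$
of a compact set $X\subset\R^n$ is called {\em sharp} if there exist a unit vector $\nu$ and $\kappa>k(y,\nu)$
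such that
\[
\langle z-y,\nu\rangle\leq-\frac\kappa2|z-y|^2\quad\hbox{for all }z\in X\hbox{ close to }y .
\]
Any point of $X$ of maximal norm is sharp. This is trivial if $X=\{0\}$, and otherwise it follows from
$k(y,y/|y|)\leq c/|y|<1/|y|$. Hence
\begin{equation}\label{farthest}
\hbox{if $q$ is the only sharp point of $X$, then }|z|<|q|\hbox{ for all }z\in X\setminus\{q\}.
\end{equation}

\begin{lemm}\label{Test}
Let $y$ be a sharp point of $X$ and let $q\neq y$. There exist a nonnegative $\Phi\in{\cal C}^2_c(\R^n)$ with
$\Phi(y)>0=\Phi(q)$, an open set $V\supset X$ and a constant $C$ such that $L(\Phi\circ u)\geq-Cb$ for any
solution $u$ with values in $V$. This holds in any number of variables.
\end{lemm}
{\em Proof} --- Choose $\lambda\geq0$ and $\kappa'$ with $\lambda c+|\nu-\lambda y|<\kappa'<\kappa$, and let
$\phi(z):=\langle z-y,\nu\rangle+\frac{\kappa'}2|z-y|^2$. Take $\varepsilon<|y-q|/2$ so small that, for
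$|z-y|\leq2\varepsilon$, we have $\lambda c+|\nabla\phi(z)-\lambda z|\leq\kappa'$ and, if moreover $z\in X$,
$\phi(z)\leq-\frac12(\kappa-\kappa')|z-y|^2$. Where $|u-y|\leq2\varepsilon$ we then have
\[
\langle\nabla\phi(u),f\rangle\leq\kappa'Q+(\lambda+\kappa')b .
\]
Let $\eta:=(\kappa-\kappa')\varepsilon^2/4$ and let $V$ be the complement of
$\{\varepsilon\leq|z-y|\leq2\varepsilon,\ \phi\geq-\eta\}$. Set $\Phi:=\zeta\,(\phi+\eta)_+^3$, where $\zeta$ is
a cut-off function supported in $B(y,2\varepsilon)$ and equal to $1$ on $B(y,\varepsilon)$. On
$B(y,\varepsilon)$, $\Phi$ is a convex nondecreasing function of $\phi$, and $\Phi$ vanishes near every other
point of $V$. Since $D^2\phi=\kappa'I$, the result follows from (\ref{chain}).\bbox

\section{A family of convex bodies}
\subsection{The meridians}
We identify $\R^2$ with $\mathbb{C}$. For $r\geq c$, $r>0$, we set
\[
s:=\sqrt{r^2-c^2},\qquad\alpha:=\arccos\frac cr,\qquad G(r):=s-c\alpha ,
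\]
so that $\alpha'=c/(rs)$ and $G'=s/r$. Given $c\leq h_0\leq r_0$, consider for $r\geq r_0$ the problem
\begin{equation}\label{ode}
h'=F(r,h):=\frac{ch+s\sqrt{r^2-h^2}}r,\qquad h(r_0)=h_0 .
\end{equation}
For $c\leq h\leq r$ we write $h=r\cos\psi$ and $\chi:=\alpha-\psi$, with $\psi,\chi\in[0,\pi/2]$. Then
$F=r\cos\chi$. Thus $F$ is continuous in $(c,r,h)$ (with $F=0$ at $r=0$), lies between $0$ and $r$, is
nonincreasing in $h$, and equals $c<1$ when $h=r$. It follows that (\ref{ode}) has a unique solution, and that
$c<h<r$ for $r>r_0$. By uniqueness and Ascoli's theorem this solution depends continuously on $(c,r_0,h_0)$.
In terms of $\psi$ the equation reads
\begin{equation}\label{psi}
r\psi'=(1-c)\cot\psi-s .
\end{equation}
For a constant $\beta$ define $\varphi$ by
\begin{equation}\label{phi}
(1-c)\varphi=\psi+G-\beta .
\end{equation}
Then $r\varphi'=\cot\psi>0$ for $r>r_0$, and $\varphi\to\infty$. We call $r\longmapsto y=re^{i\varphi}$ an
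{\em extremal arc}. With $\theta:=\varphi-\psi$, its unit tangent is $ie^{i\theta}$ and its element of length is
$dr/\sin\psi$. Its normal $\nu:=e^{i\theta}$ satisfies $\langle y,\nu\rangle=h$, and its curvature is
\[
\theta'\sin\psi=\frac{c\cos\psi+s\sin\psi}r=\cos\chi .
\]
For each $t\in\R$ we now define a ${\cal C}^1$ curve $\Gamma_{c,t}$ which leaves the point $t$ of the real axis
vertically upwards.
\begin{itemize}
\item If $t\leq c$, let $\theta_0\in[0,\pi/2)$ satisfy $\cos\theta_0=(1-c)/(1-t)$. We follow the unit circle
$t-1+e^{i\theta}$ for $0\leq\theta\leq\theta_0$, and reach the point $e^{i\theta_0}(c+i(1-c)\tan\theta_0)$, whose
modulus we call $r_0$. We continue along the extremal arc with $h_0=c$ and
$\beta=(1-c)(\tan\theta_0-\theta_0)$. It starts with $\psi=\alpha$ and $\varphi=\theta_0+\alpha<\pi$, hence at
the same point and with the same tangent. (If $c=t=0$ then $r_0=0$, and these values are limits, since
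$h\leq r^2/2$.)
\item If $t>c$, we follow the circle $te^{i\varphi}$ for $0\leq\varphi\leq G(t)/(1-c)$, and continue along the
extremal arc with $r_0=h_0=t$ and $\beta=0$.
\end{itemize}
In both cases we stop when the curve first returns to the real axis, which for large $t$ happens on the circular
part. We denote the endpoint by $-R(c,t)$. Thus $R(c,t)$ is the first $r\geq r_0$ at which the increasing function
$\psi+G-\beta$ is at least $(1-c)\pi$. The modulus $|y|$ is nondecreasing along $\Gamma_{c,t}$, and the angle
$\theta$ of the normal increases from $0$ to a value $\theta_1\in(\pi/2,\pi]$.

Given a unit vector $e\in\R^n$, we identify the real axis with $\R e$ and rotate $\Gamma_{c,t}$ around it. We
obtain the boundary of a compact convex body $D_{c,t}$, with
\begin{equation}\label{axis}
D_{c,t}\cap\R e=[-R(c,t),t]\,e,\qquad D_{c,t}\subset\{\langle z,e\rangle\leq t\}.
\end{equation}
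The boundary is of class ${\cal C}^{1,1}$ away from the {\em vertex} $-R(c,t)e$. By the continuous dependence in
(\ref{ode}), $R(c,t)$ and $D_{c,t}$ depend continuously on $(c,t)\in[0,1)\times\R$, the latter for the Hausdorff
distance. If $t>c$, then $D_{c,t}$ contains the ball $B(0,t)$.

\begin{lemm}\label{Radius}
We have $R(c,t)>2-t$ for $t\leq c$, and $R(c,t)>R(c,c)$ for $t>c$. Consequently
\[
\overline R(c):=\min_{t\in\R}R(c,t)=\min_{t\leq c}R(c,t)
\]
exists and is continuous in $c$. Moreover $\overline R(c)>2-c$ and $G(\overline R(c))<(1-c)\pi$.
\end{lemm}
{\em Proof} --- For $t\leq c$ the radius of curvature of $\Gamma_{c,t}$ is at least $1$. Projecting the curve on
its final normal $e^{i\theta_1}$ we get
\[
(R(c,t)+t)\,|\cos\theta_1|\geq\int_0^{\theta_1}\sin(\theta_1-\theta)\,d\theta=1+|\cos\theta_1| .
\]
Here $\theta_1<\pi$, so $R(c,t)+t>2$.

Let $t>c$. At $r=t$ the solution of (\ref{ode}) attached to $t$ is larger than the one attached to $c$. The two
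never meet, because $F$ is locally Lipschitz in $h$ where $h<r$. So for $r\geq t$ the angle $\psi$ is strictly
smaller for the parameter $t$ than for the parameter $c$. Since $\beta=0$ for both, $R(c,t)>R(c,c)$. Lastly
$G(R(c,c))=(1-c)\pi-\psi<(1-c)\pi$.\bbox

\subsection{The curvature of the bodies}
We define a continuous function $\kappa$ on $\Gamma_{c,t}$. It equals $\cos\chi$ on the extremal arc. On the
circular part it equals $1$ if $t\leq c$ and $c/t$ if $t>c$. By rotation, this attaches a number $\kappa$ to each
pair $(y,\nu)$, where $y\in\partial D_{c,t}$ and $\nu$ is an outer unit normal at $y$, except when $y$ is the
vertex and $\nu$ is interior to the normal cone. In that case we set $\kappa:=1$.

\begin{lemm}\label{Barrier}
Assume that $c>0$ or $t\leq c$, so that $0<\kappa\leq1$.
\begin{itemize}
\item[(a)] On the smooth pieces of $\partial D_{c,t}$ all principal curvatures are at least $\kappa$. At interior
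points of the extremal arc, the principal curvature along the parallels is strictly larger than $\kappa$.
\item[(b)] For any pair $(y,\nu)$ and any $\kappa'<\kappa$, we have
$\langle z-y,\nu\rangle\leq-\frac{\kappa'}2|z-y|^2$ for all $z\in D_{c,t}$ close to $y$.
\item[(c)] We have $k(y,\nu)\leq\kappa$. If $t\leq c$, then for all $z\in\R^n$ and all unit vectors $\xi$,
\begin{equation}\label{lipschitz}
k(z,\xi)\leq\kappa+|z-y|+|\xi-\nu| .
\end{equation}
\end{itemize}
\end{lemm}
{\em Proof} --- On an extremal arc (\ref{psi}) gives
\begin{equation}\label{chi}
r\chi'=\cot\alpha+s-(1-c)\cot\psi .
\end{equation}
Since $\cot\alpha=c/s$, this vanishes exactly when $\tan\psi=(1-c)s/(c+s^2)$, that is when $\chi=\arctan s$.
If $t<c$, the arc starts with $\chi=0<\arctan s$. At a first point of equality we would have
$\chi'=0<(\arctan s)'$, which is impossible. Hence, using continuity in $t$ for the second statement,
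\begin{equation}\label{chibound}
\chi'\neq0\ \hbox{ if }t<c,\qquad\chi\leq\arctan s\ \hbox{ if }t\leq c .
\end{equation}

(a) The claim is clear on the spherical part, and the meridian curvature of the remaining part is $\kappa$. The
curvature along the parallels is $\sin\theta/(r\sin\varphi)$, so we must show that
\[
g:=\sin\theta-\kappa r\sin\varphi=\sin\varphi\,\sin\psi\,\big((1-c)\cot\psi-s-\cot\varphi\big)
\]
is positive inside the extremal arc. At both ends of this arc $g\geq0$. Since
$d(\sin\theta)=\kappa\,d(r\sin\varphi)$, we have $g'=r\sin\varphi\,\sin\chi\,\chi'$, and $\chi>0$ because $h>c$.
So if $g$ is not positive, it has a nonpositive interior minimum, at which $\chi'=0$. By (\ref{chibound}) this
forces $t\geq c$, hence $\beta=0$. At that point (\ref{phi}) gives
\[
(1-c)(\varphi-\alpha)=s-\chi=s-\arctan s>0 ,
\]
and (\ref{chi}) then gives $g=\sin\varphi\sin\psi(\cot\alpha-\cot\varphi)>0$, a contradiction.

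(b) Away from the vertex the boundary is locally a ${\cal C}^{1,1}$ graph, and the claim follows from (a) and the
continuity of $\kappa$. Let $y$ be the vertex. If $\nu$ is interior to the normal cone, then
$\langle z-y,\nu\rangle\leq-\varepsilon|z-y|$ on $D_{c,t}$ for some $\varepsilon>0$. Otherwise we rotate $z$
around the axis into the half-plane of $\nu$. This preserves $|z-y|$ and does not decrease
$\langle z-y,\nu\rangle$. The claim then follows because the curvature of $\Gamma_{c,t}$ at its endpoint is at
least $\kappa$.

(c) Where $\kappa=1$ there is nothing to prove. On the sphere of radius $t>c$ take $\lambda=1/t$. On an extremal
arc take $\lambda:=\sin\chi/s$. Then
\[
\nu-\lambda y=\frac{\sin\psi}{\sin\alpha}\,e^{i(\varphi-\alpha)},\qquad
\lambda c+|\nu-\lambda y|=\frac{\sin\chi\cos\alpha+\sin(\alpha-\chi)}{\sin\alpha}=\cos\chi .
\]
If $t\leq c$, then $\lambda\leq1$ by (\ref{chibound}), and the same $\lambda$ gives (\ref{lipschitz}).\bbox

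\subsection{Sliding the bodies}
\begin{lemm}\label{Slide}
Let $X$ be a compact set whose only sharp point is $q$, and choose $e$ so that $q=-|q|e$.
\begin{itemize}
\item[(a)] If $q\neq0$, $t_1\geq-|q|$ and $R(c,t)>|q|$ for all $t\geq t_1$, then $X\subset D_{c,t_1}$.
\item[(b)] If $|q|<\overline R(c)$, then $X=\{q\}$.
\end{itemize}
\end{lemm}
{\em Proof} --- (a) Fix $T>\max(1,t_1,2|q|)$. Take $c'>c$ close to $c$ and $\vartheta\in(\frac12,1)$ close to
$1$, with $c\leq\vartheta c'$, and let $E_t:=\vartheta D_{c',t}$. By continuity and (\ref{axis}), $q$ is interior
to $E_t$ for all $t\in[t_1,T]$. By (\ref{farthest}), $X\subset E_T$.

If $X\not\subset E_{t_1}$, there is a $t\in[t_1,T]$ such that $X\subset E_t$ and $X$ contains a point
$\vartheta y\in\partial E_t$. This point is not $q$. Apply Lemma \ref{Barrier} to $D_{c',t}$ at $y$. Part (b)
holds for $E_t$ at $\vartheta y$ with any constant less than $\kappa/\vartheta$, whereas
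\[
k_c(\vartheta y,\nu)=\inf_{\lambda\geq0}\big(\lambda c/\vartheta+|\nu-\lambda y|\big)
\leq k_{c'}(y,\nu)\leq\kappa<\kappa/\vartheta .
\]
So $\vartheta y$ is a sharp point of $X$, which is excluded. Hence $X\subset\vartheta D_{c',t_1}$, and we let
$(c',\vartheta)\to(c,1)$.

(b) If $q=0$ this is (\ref{farthest}). Otherwise (a) with $t_1=-|q|$ and (\ref{axis}) show that
$\langle z,e\rangle\leq-|q|$ on $X$, and we conclude by (\ref{farthest}).\bbox

\section{A maximum principle for limit sets}
By a {\em blow-up sequence} we mean a sequence of solutions $u_j$ on $B_j$, with the same $\Lambda$, $c$ and $M$,
with coefficients $A_j$ and constants $b_j\to0$, and such that
\[
\sup_{B_j}|u_j|^2-\sup_{B_1}|u_j|^2\longrightarrow0 .
\]
Given a subsequence, let $X_r$ be the set of cluster points of all sequences $(y_j)$ with $y_j\in u_j(B_r)$. The
closure $X$ of $\bigcup_rX_r$ is called the {\em limit set} of the subsequence. For each $r$, the range
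$u_j(B_r)$ lies in any given neighbourhood of $X$ when $j$ is large.

\begin{theo}\label{MaxPrinciple}
Any blow-up sequence has a subsequence which converges in $L^1_{loc}(\R^m)$ to a constant $q$. The limit set of
this subsequence has $q$ as its only sharp point.
\end{theo}
{\em Proof} --- Let $w_j:=\sup_{B_j}|u_j|^2-|u_j|^2\geq0$. By (\ref{square}) and (\ref{harnack}), $w_j\to0$ in
$L^1_{loc}$. Let $\varepsilon_j:=b_j+1/j$ and $\zeta\in{\cal C}^\infty_c(\R^m)$. Testing (\ref{square}) with
$\zeta^2/(w_j+\varepsilon_j)$ we obtain, for large $j$,
\[
2(1-c)\int\frac{\zeta^2Q_j}{w_j+\varepsilon_j}\leq\Lambda\int|\nabla\zeta|^2+2\int\zeta^2 .
\]
By the Cauchy--Schwarz inequality $\int\zeta^2\sqrt{Q_j}\to0$. Hence $\nabla u_j\to0$ in $L^1_{loc}$, and a
subsequence converges to a constant $q$.

Its limit set $X$ has at least one sharp point. Suppose that $y\neq q$ is one, take $\Phi$ from Lemma \ref{Test},
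and let $K:=\max_X\Phi>0$. Fix $r$. For large $j$ we have, on $B_{4r}$,
\[
L_j(\Phi\circ u_j)\geq-Cb_j,\qquad\Phi\circ u_j\leq K+o(1),
\]
while $\Phi\circ u_j\to\Phi(q)=0$ in $L^1(B_{2r})$. Thus (\ref{harnack}) gives $\Phi\leq(1-\delta)K$ on $X_r$.
Since $r$ is arbitrary, $K\leq(1-\delta)K$, which is absurd.\bbox

\noindent
If $U$ is a solution on $\R^m$ with $b=0$, the maps $U(j\,\cdot)$ form a blow-up sequence. Therefore
\begin{equation}\label{entire}
\hbox{the closure of $U(\R^m)$ has exactly one sharp point.}
\end{equation}

\section{H\"older continuity below the threshold}
\begin{lemm}\label{Iteration}
Fix $m,n,\Lambda,c,M$, and assume that the limit set in Theorem \ref{MaxPrinciple} is always reduced to $\{q\}$.
Then (\ref{holder}) holds.
\end{lemm}
{\em Proof} --- By scaling we consider solutions on $B_1$ with $b\leq1$. Let $\omega(r):=\osc_{B_r}u$.

{\em First step: $\omega(r)\to0$ as $r\to0$, uniformly in $u$.} Otherwise there are $\varepsilon>0$ and solutions
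$u_j$ whose oscillation on the ball of radius $j^{-j}$ exceeds $\varepsilon$. Among the radii
$j^{-1},\dots,j^{-j}$ there is one, say $\rho_j$, such that
\[
\sup_{B_{j\rho_j}}|u_j|^2-\sup_{B_{\rho_j}}|u_j|^2\leq M^2/j .
\]
Then $u_j(\rho_j\,\cdot)$ is a blow-up sequence. By hypothesis a subsequence converges uniformly on $B_1$ to a
constant, a contradiction.

{\em Second step: decay.} We use the functions $\pm\langle\nu,y\rangle+|y|^2$, as in \cite{LU} and \cite{Helein}.
Assume that $\omega(4r)\leq\delta/4$, and let $\bar u:=\avg_{B_{2r}}u$. For a unit vector $\nu$, the function
$v:=\langle\nu,u-\bar u\rangle+|u-\bar u|^2$ satisfies $Lv\geq-2b$ on $B_{4r}$, by (\ref{chain}). Hence
(\ref{harnack}) gives
\[
\sup_{B_r}\langle\nu,u-\bar u\rangle\leq(1-\delta)\sup_{B_{4r}}\langle\nu,u-\bar u\rangle+\omega(4r)^2+Cr^2 .
\]
We add the inequalities for $\nu$ and $-\nu$ and take the supremum over $\nu$:
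\[
\omega(r)\leq(1-\delta)\omega(4r)+2\omega(4r)^2+Cr^2\leq(1-\delta/2)\,\omega(4r)+Cr^2 .
\]
By the first step this applies below a radius independent of $u$. Iterating it gives (\ref{holder}).\bbox

\noindent
Theorem \ref{MaxPrinciple}, Lemma \ref{Slide}(b) and Lemma \ref{Iteration} together give the following.
\begin{theo}\label{Subcritical}
If $M<\overline R(c)$, then (\ref{holder}) holds.
\end{theo}

\section{The critical case}
\begin{theo}\label{Critical}
If $M=\overline R(c)$, then (\ref{holder}) holds.
\end{theo}
Let $u_j$, $q$ and $X$ be as in Theorem \ref{MaxPrinciple}. By Lemma \ref{Iteration} we must show that $X=\{q\}$,
and by Lemma \ref{Slide}(b) we may assume that $q=-Me$. We write $D_t:=D_{c,t}$. Note that $q\in D_t$ for all
$t\geq-M$. We need two lemmas.

\begin{lemm}\label{Rigidity}
If $t\leq c$ and $X\subset D_t$, then $X\setminus\{q\}$ lies in the interior of $D_t$.
\end{lemm}
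{\em Proof} --- Suppose that $y\in X\cap\partial D_t$ and $y\neq q$. By (\ref{farthest}), $|y|<M$.

{\em First step: there is a nonconstant continuous solution $U$ on $\R^m$, with $b=0$, such that $U(0)=y$,
$U(\R^m)\subset X$ and $|U|<M$.} By the definition of $X$ and a diagonal argument, we can select and dilate terms
of the sequence so as to obtain solutions $\tilde u_i$ on $B_i$ with the following properties. Their constants $b$
tend to $0$, their ranges lie within distance $1/i$ of $X$, they tend to $q$ in $L^1(B_1)$, and
$\tilde u_i(x_i)\to y$ for some Lebesgue points $x_i\in B_1$.

Fix $0<\eta<\min(2^{-m}|q-y|,M-|y|)$. The mean of $|\tilde u_i-y|$ on $B(x_i,\rho)$ is continuous in $\rho$. For
large $i$ it is less than $\eta$ when $\rho$ is small and larger than $\eta$ when $\rho=2$. So it equals $\eta$
for some $\rho_i\in(0,2)$. Let $U_i(x):=\tilde u_i(x_i+\rho_ix)$. Since
$\avg_{B_1}|U_i|^2\leq M(|y|+\eta)<M^2$, (\ref{square}) and (\ref{harnack}) give
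\[
\limsup_{i\to\infty}\ \sup_{B_r}|U_i|<M\quad\hbox{for every }r\geq1 .
\]
By Theorem \ref{Subcritical} the $U_i$ are uniformly H\"older continuous on each ball. A subsequence converges
locally uniformly to a map $U$ with values in $X$, such that $|U|<M$, $U(0)=y$ and $\avg_{B_1}|U-y|=\eta$.

It remains to see that $U$ is a solution. We test the equation of $U_i$ with $\zeta^2(U_i-U_i(x))$, where $\zeta$
is a cut-off function on $B(x,2\rho)$. For $x$ in a fixed ball and small $\rho$ this gives
$\int_{B(x,\rho)}(Q_i+|f_i|)\leq C\rho^{m-2+2\mu}$, with $C$ and $\mu>0$ independent of $i$. So for any
$\zeta\in{\cal C}_c^\infty(\R^m)$ the Newtonian potentials $P_i$ of $\zeta f_i$ are bounded and equicontinuous.
Since
\[
\int|\nabla(P_i-P_l)|^2=\int\zeta\langle f_i-f_l,P_i-P_l\rangle ,
\]
the sequence $f_i$ is precompact in $W^{-1,2}_{loc}$. By $H$-compactness there is a coefficient $A$ such that,
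along a subsequence, $f_i\to f:=-LU$ and $Q_i\to Q$ as distributions, hence as measures. As $U_i\to U$ locally
uniformly, the inequalities (\ref{system}) pass to the limit, with $b=0$.

{\em Second step: $U(\R^m)\subset\partial D_t$.} It suffices to show that $U^{-1}(\partial D_t)$ is open. Let
$y_0=U(x_0)\in\partial D_t$. It is not the vertex, because $|y_0|<M\leq R(c,t)$. Near $y_0$ the signed distance
$d$ to $\partial D_t$, negative inside, is of class ${\cal C}^{1,1}$. We extend $\kappa$ so that it is constant
along normals. By Lemma \ref{Barrier},
\[
D^2d+\nabla d\otimes\nabla d\geq(\kappa-|d|)I\quad\hbox{a.e.},\qquad k(z,\nabla d(z))\leq\kappa+|d| .
\]
The left hand side of the first inequality is $e^{-d}D^2(e^d)$. We apply (\ref{chain}) to mollifications of $e^d$
and pass to the limit. We find that $p:=1-e^{d\circ U}\geq0$ satisfies, near $x_0$,
\[
Lp\leq2\,e^{d\circ U}\,|d\circ U|\,Q\leq2pQ .
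\]
We remove the right hand side by means of a weight, a device used in \cite{JK} and \cite{Helein}. Where
$|U-y_0|\leq\frac12$, the function $w:=1+4|U-y_0|^2$ satisfies $Lw\geq4Q\geq2wQ$. Hence
\[
{\rm div}\big(w^2A\nabla(p/w)\big)=wLp-pLw\leq0 .
\]
Since $p/w$ is continuous, nonnegative and zero at $x_0$, the weak Harnack inequality for the coefficient $w^2A$
shows that it vanishes near $x_0$.

{\em Third step: $U$ uses at most one meridian.} Let $\Sigma:=\partial D_t\cap\{|z|\leq r_0\}$. This is a closed
cap of a unit sphere, of angular radius $\theta_0<\pi/2$. Let $O:=\{|U|>r_0\}$. On $O$ the map $U$ takes values in
the smooth part of $\partial D_t$ generated by the extremal arc. Let $\kappa_2$ be the curvature along the
parallels, and $Q'$ the part of $Q$ due to the components of $\nabla U$ along them. Then
\[
0=L(d\circ U)=\kappa Q+(\kappa_2-\kappa)Q'-\langle\nu,f\rangle\geq(\kappa_2-\kappa)Q' .
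\]
By Lemma \ref{Barrier}(a), $Q'=0$. So $U$ maps each component of $O$ into a single meridian (for $n=2$ this is
obvious).

Moreover $O$ has at most one component. Indeed let $O'$ be one. For small $\varepsilon>0$, the function $v$ which
equals $(|U|^2-r_0^2-\varepsilon)_+$ on $O'$ and $0$ elsewhere is bounded, is not identically zero, and satisfies
$Lv\geq0$ on $\R^m$. By (\ref{harnack}), $\avg_{B_r}v\to\sup v$ as $r\to\infty$. Hence
$|O'\cap B_r|/|B_r|\to1$, and this cannot hold for two disjoint sets.

{\em Conclusion.} The closure $Y$ of $U(\R^m)$ is connected and is not a point. It is contained in
$\Sigma\cup\Gamma$, where $\Gamma$ is one extremal arc, attached to $\Sigma$ at a point $y_1$. We show that $Y$ has
two sharp points, in contradiction with (\ref{entire}).

If $Y\cap\Sigma$ has at most one point, then $Y$ is a subarc of $\Gamma$. Both its endpoints are sharp, as one
sees by taking for $\nu$ the outward tangent. Otherwise the smallest ball containing $Y\cap\Sigma$ has radius at
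most $\sin\theta_0<1$, and its boundary contains at least two points of $Y\cap\Sigma$. Recall that $k\leq1$. If
$Y\subset\Sigma$, these two points are sharp. If not, one of them differs from $y_1$ and is sharp, and a point of
$Y$ of maximal norm, which lies outside $\Sigma$, is another sharp point.\bbox

\begin{lemm}\label{Vertex}
There is an absolute constant $\varepsilon>0$ such that, for $-M\leq t\leq c$, the inclusion
$X\setminus B(q,\varepsilon)\subset D_t$ implies $X\subset D_t$.
\end{lemm}
{\em Proof} --- Let $\varepsilon\leq1/8$, $d:={\rm dist}(\cdot,D_t)$ and $w(z):=\varepsilon-|z-q|^2$. Let $\tau$
be the maximum of $d/w$ on $X\cap\overline{B(q,\varepsilon)}$. Since $q\in D_t$ we have $\tau\leq2$. Suppose that
$\tau>0$. The maximum is then attained at a point $z_0\neq q$ of the open ball, and
$d(z_0)\leq\tau\varepsilon$. Write $z_0=y+d(z_0)\nu$, where $y$ is the projection of $z_0$ on $D_t$.

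Let $\kappa$ be attached to $(y,\nu)$, and choose $\kappa'\in(0,\kappa)$ with
$\kappa'\geq\kappa-\tau\varepsilon$. By Lemma \ref{Barrier}(b) and the continuity of the projection,
$d(z)\geq|z-y+\nu/\kappa'|-1/\kappa'$ near $z_0$, with equality at $z_0$. On the other hand $d\leq\tau w$ on $X$
near $z_0$. Expanding both functions at $z=z_0+\zeta\in X$ we get
\[
\langle p,\zeta\rangle+\frac{\kappa''}2\big(|\zeta|^2-\langle\nu,\zeta\rangle^2\big)+\tau|\zeta|^2
\leq o(|\zeta|^2),
\]
where
\[
p:=\nu+2\tau(z_0-q),\qquad\kappa'':=\frac{\kappa'}{1+\kappa'd(z_0)}\geq\kappa-2\tau\varepsilon .
\]
Let $\xi:=p/|p|$. Then $|p-\nu|\leq2\tau\varepsilon$, $|\xi-\nu|\leq4\tau\varepsilon$ and
$\langle\nu,\zeta\rangle^2\leq2\langle\xi,\zeta\rangle^2+32\tau^2\varepsilon^2|\zeta|^2$. The term
$\langle\xi,\zeta\rangle^2$ is negligible with respect to $|\langle\xi,\zeta\rangle|$. Hence, for an absolute
constant $C$ and all $z\in X$ close to $z_0$,
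\[
\langle\xi,\zeta\rangle\leq-\tfrac12\big(\kappa+2\tau-C\tau\varepsilon\big)|\zeta|^2 .
\]
But $k(z_0,\xi)\leq\kappa+5\tau\varepsilon$ by (\ref{lipschitz}). If $(C+5)\varepsilon<2$, then $z_0$ is a sharp
point of $X$ different from $q$, which is impossible.\bbox

\noindent
{\em Proof of Theorem \ref{Critical}} --- Let $I$ be the set of $t\in[-M,c]$ such that $X\subset D_t$. It is
closed. For $t>c$ we have $R(c,t)>M$ by Lemma \ref{Radius}, hence $X\subset D_t$ by Lemma \ref{Slide}(a). So
$c\in I$. If $t\in I$, Lemma \ref{Rigidity} shows that the compact set $X\setminus B(q,\varepsilon)$ is interior
to $D_t$. It is therefore contained in the convex body $D_{t'}$ for all $t'$ close to $t$, and Lemma \ref{Vertex}
shows that $I$ is open in $[-M,c]$. Thus $-M\in I$, and (\ref{axis}) and (\ref{farthest}) give $X=\{q\}$.\bbox

\section{Existence of irregular solutions}
We first parametrise the meridians.
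\begin{lemm}\label{Loops}
Let $t<c$ and $\varepsilon\geq0$. There is a ${\cal C}^2$ map $\gamma:[0,1]\longrightarrow\R^2$ with
$\gamma(0)=\gamma(1)$, $\gamma'\neq0$ and $\max|\gamma|=R(c,t)$, such that $g:=-\gamma''/|\gamma'|^2$ satisfies
\[
|g|\leq1+\varepsilon R(c,t),\qquad\langle\gamma,g\rangle\leq c .
\]
If $\varepsilon>0$, the last inequality is strict on $[0,1]$.
\end{lemm}
{\em Proof} --- The union of $\Gamma_{c,t}$ and of its mirror image is a ${\cal C}^2$ curve $y(\ell)$,
parametrised by arc length, which starts and ends at the vertex. Its unit tangent $T$ satisfies
$dT/d\ell=-\kappa\nu$. Let $g_0$ be equal to $\nu$ on the circular part and to $e^{i(\varphi-\alpha)}$ on the
upper extremal arc, and extend it by symmetry. It is a continuous unit vector field, with
$\langle g_0,\nu\rangle=\kappa$ and $\langle y,g_0\rangle\leq c$. Set $g:=g_0-\varepsilon\langle y,T\rangle T$.
The product $\langle y,T\rangle$ vanishes only at the point $t$, where $\langle y,g_0\rangle=t<c$. So $g$
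satisfies the stated inequalities.

We run along the curve with a speed $v>0$ such that $d(\log v)/d\ell=-\langle g,T\rangle$. Then
$\gamma''=-v^2g$. Multiplying $v$ by a constant we make the total time equal to $1$.\bbox

\begin{theo}\label{Example}
If $aM>\overline R(c)$, then the conclusion of Theorem \ref{Main}(ii) holds.
\end{theo}
{\em Proof} --- By continuity there is $t<c$ with $R(c,t)<aM$. After a dilation of the target we may assume that
$a>1$ and $M>R(c,t)$. Take $\gamma$ from Lemma \ref{Loops}, with $\varepsilon>0$ so small that $|g|<a$. We regard
it as a map into $\R^n$ and set $q:=\gamma(0)$.

Let $W:=\{1<|x|<2\}$ and let $w$ be the radial harmonic function on $W$ with boundary values $0$ and $1$. Then
$u_0:=\gamma\circ w$ equals $q$ on $\partial W$, its gradient does not vanish on $\overline W$, and
\[
-\Delta u_0=f_0:=|\nabla u_0|^2\,g\circ w\quad\hbox{in }W .
\]
Fix $x',x''\in W$ with $u_0(x')\neq u_0(x'')$. Since all our inequalities are strict, there is
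$0<\eta<\frac14|u_0(x')-u_0(x'')|$ such that
\begin{equation}\label{margin}
|f_0(x)|\leq a|p|^2,\qquad\langle y,f_0(x)\rangle\leq c|p|^2,\qquad|y|\leq M
\end{equation}
whenever $x\in W$ and $|y-u_0(x)|+|p-\nabla u_0(x)|\leq3\eta$. We work in the space ${\cal D}$ of maps in
$L^{2m/(m-2)}(\R^m)$ whose gradient is in $L^2$.

{\em First step: a solution on $\R^m$.} Let $J$ be a closed radial segment which joins the two components of
$\partial W$ and avoids $x'$ and $x''$. We make three successive approximations.

Let $S\subset W\setminus J$ be a compact set with $x'$ and $x''$ in its interior, and let $f_S$ equal $f_0$ on $S$
and $0$ elsewhere. Let $v'\in W^{1,2}_0(W)$ solve $-\Delta v'=f_S$. By the $W^{2,2m}$ estimate, $q+v'$ is as close
as we wish to $u_0$ in ${\cal C}^1(\overline W)$ if $W\setminus S$ has small measure. We fix such an $S$.

Next let $W_\rho:=\{x\in W:{\rm dist}(x,J)>\rho\}$, and let $H_\rho\subset W_0^{1,2}(W)$ be the space of maps in
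${\cal D}$ which vanish almost everywhere outside $W_\rho$. Since $m\geq3$, the segment $J$ has zero capacity, so
the union of the $H_\rho$ is dense in $W^{1,2}_0(W)$. Hence the orthogonal projection $v''$ of $v'$ on $H_\rho$,
for the Dirichlet norm, tends to $v'$ as $\rho\to0$. The difference is harmonic in a fixed neighbourhood of $S$,
so it tends to $0$ uniformly on $S$ together with its gradient. We fix a small $\rho$, with $S\subset W_\rho$.

Lastly let $\sigma_0$ equal $1$ on $W_\rho$ and $\Lambda$ elsewhere, and let $v\in{\cal D}$ solve
$-{\rm div}(\sigma_0\nabla v)=f_S$. As $\Lambda\to\infty$, $\int\sigma_0|\nabla v|^2$ remains bounded. Hence any
weak limit of $v$ has zero gradient outside $W_\rho$. Up to a null set, the complement of $W_\rho$ is a connected
open set which contains $\{|x|>2\}$. So the limit belongs to $H_\rho$, and testing the equation with $H_\rho$
identifies it with $v''$. Since $v-v''$ is harmonic in $W_\rho$, it also tends to $0$ uniformly on $S$ together
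with its gradient.

We can thus choose $S$, $\rho$ and $\Lambda$ so that
\begin{equation}\label{close}
|q+v-u_0|+|\nabla v-\nabla u_0|\leq\eta\quad\hbox{on }S .
\end{equation}
By (\ref{margin}), $u:=q+v$ satisfies (\ref{system}) on $S$, with $b=0$ and with $|\nabla u|^2$ in place of $Q$.
Outside $S$ the first two inequalities are trivial, because $f_S=0$ and $c\geq0$. For any unit vector $\nu$, the
map $(\langle\nu,u\rangle-M)_+\nu$ belongs to ${\cal D}$ and vanishes on $S$. Using it as a test function we see
that it vanishes everywhere. Hence $|u|\leq M$, and $u$ is a nonconstant solution on $\R^m$. It is continuous by
De Giorgi's theorem, since $f_S$ is bounded.

{\em Second step: a discontinuous solution.} The idea of deducing irregularity from the failure of a Liouville
theorem goes back to Ivert \cite{Ivert}. For $j\geq1$ and a small $\tau>0$ let
\[
x_j:=(2^{-j},0,\dots,0),\qquad d_j:=2^{-j-2},\qquad r_j:=\tau2^{-j}d_j .
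\]
The balls $B(x_j,d_j)$ are disjoint. Let $\sigma$ equal $1$ on $\bigcup_j(x_j+r_jW_\rho)$ and $\Lambda$
elsewhere, and set
\[
f_j(x):=r_j^{-2}f_S\Big(\frac{x-x_j}{r_j}\Big),\qquad v_j(x):=v\Big(\frac{x-x_j}{r_j}\Big).
\]
Let $w_j\in{\cal D}$ solve $-{\rm div}(\sigma\nabla w_j)=f_j$. Sobolev's inequality gives
$\|\nabla w_j\|_{L^2}\leq Cr_j^{(m-2)/2}$. So $u:=q+\sum_jw_j$ is well defined, and
$-{\rm div}(\sigma\nabla u)=f:=\sum_jf_j$.

The bound on the Green function gives
\[
|w_j|+|v_j|\leq C(r_j/d_j)^{m-2}\leq C\tau2^{-j}\quad\hbox{outside }B(x_j,d_j/2),
\]
with $C$ independent of $j$ and $\tau$. On $B(x_j,d_j)$ the map $u-q-v_j$ solves the homogeneous equation, and it
is bounded by $C\tau$ near the boundary. By the maximum principle it is bounded by $C\tau$ on the whole ball. It
is harmonic in $x_j+r_jW_\rho$, so its gradient is at most $C\tau/r_j$ on $x_j+r_jS$. Hence, if $\tau$ is small,
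every map $u(x_j+r_j\,\cdot)$ satisfies (\ref{close}) in place of $q+v$, with $2\eta$ in place of $\eta$.

As in the first step we deduce that $u$ satisfies (\ref{system}) on $\R^m$, with $b=0$ and with $|\nabla u|^2$ in
place of $Q$. It is continuous away from the origin, while for all $j$
\[
|u(x_j+r_jx')-u(x_j+r_jx'')|\geq|u_0(x')-u_0(x'')|-4\eta>0 .
\]
So $u$ has no limit at the origin.\bbox

\noindent
{\em Remark} --- Both examples solve systems $-Lu=f(x,u,\nabla u)$ whose right hand side obeys the growth
condition and the one-sided condition for {\em all} values of its arguments. Indeed, where $f(x)\neq0$ set
$f(x,y,p):=\zeta(y-u(x))\,|p|^2f(x)/|\nabla u(x)|^2$, with a cut-off function $\zeta$ supported in $B(0,\eta)$
such that $\zeta(0)=1$, and set $f(x,y,p):=0$ elsewhere. The claim follows from (\ref{margin}).

\section{The proof of the main theorem}
Theorems \ref{Subcritical} and \ref{Critical}, applied to $au$, give (\ref{holder}) when
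$aM\leq\overline R(a^*)$. If $b=0$ and $u$ is defined on $\R^m$, we let $r\to\infty$ in (\ref{holder}) and find
that $u$ is constant. Theorem \ref{Example} gives (ii) when $aM>\overline R(a^*)$. It only remains to check that
$R(c)=\overline R(c)$.

Lemma \ref{Loops} with $\varepsilon=0$ shows that $R(c)\leq R(c,t)$ for all $t<c$, hence
$R(c)\leq\overline R(c)$. Conversely let $\gamma$ satisfy (\ref{loop}), with $\max|\gamma|<\overline R(c)$. Let
$X$ be its image and $q:=\gamma(0)$. If $X$ had a sharp point $y\neq q$, Lemma \ref{Test} would give a convex
function $\Phi\circ\gamma$ on $[0,1]$ which vanishes at both ends and is positive somewhere. This is impossible.
So $q$ is the only sharp point of $X$, and $\gamma$ is constant by Lemma \ref{Slide}(b). Thus
$R(c)\geq\overline R(c)$.

This proves Theorem \ref{Main}. The formula for $R$ given in the introduction is (\ref{ode}) and (\ref{phi}) with
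$\varphi=\pi$, and the properties of $R$ listed there follow from Lemma \ref{Radius}.\bbox

\end{document}
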